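\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[vlined,boxruled,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}
\DontPrintSemicolon
\newcommand{\cms}{\textsc{cms}}
\newcommand{\tcms}{Tree-\textsc{cms}}
\newcommand{\opt}{\textsc{opt}}
\newcommand{\eps}{\varepsilon}
\spnewtheorem{fact}{Fact}{\bfseries}{\itshape}

\begin{document}

\title{Polylogarithmic Hardness of Machine Minimization and of
Scheduling on Tree-Structured Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Tree-Structured Machines}
\institute{}
\maketitle

\begin{abstract}
The blocks of a multi-instance GPU form a tree, and the GPU can run any set of
blocks in which none contains another. Casey, Rajaraman, Stalfa and Tan asked how
well splittable jobs can be scheduled on such machines. We show that the minimum
number of machines is hard to approximate within
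$\Omega(\sqrt{\log n}/\log\log n)$, unless NP has quasi-polynomial time
algorithms. This holds even if each of the $n$ jobs needs just one block from a
list, which is a special case of the classical \emph{discrete machine
minimization} problem. For that problem we improve exponentially on the
$\Omega(\log\log n)$ hardness of Chuzhoy and Naor (STOC 2004), and come within
roughly a square of the $O(\log n/\log\log n)$ ratio of randomized rounding. For
trees of any fixed height $h$, we show that the best polynomial time ratio is
exactly $h+1$ unless $\mathrm P=\mathrm{NP}$. We also rule out an asymptotic
approximation scheme for machines with a single configuration.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A multi-instance GPU can be divided into isolated pieces, each serving a different
inference job. Casey, Rajaraman, Stalfa and Tan~\cite{CRST} modeled this as
\emph{Configurable Machine Scheduling} (\cms). They proved that \cms\ has a
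logarithmic approximation, and that this is best possible because arbitrary
configurations can encode set cover. Real hardware is far from arbitrary. In the
example they give, Nvidia's A100, the pieces are the nodes of a tree, and two
pieces can be used together if neither is an ancestor of the other. They asked
whether such structure leads to better algorithms.

We show that the problem remains polylogarithmically hard on trees. Our proof
applies to a much older problem. In \emph{discrete machine minimization}, each job
comes with a list of time intervals and must be run in one of them, a machine runs
one job at a time, and the number of machines is to be minimized. Randomized
rounding gives ratio $O(\log n/\log\log n)$~\cite{RT}, and Chuzhoy and
Naor~\cite{CN} proved hardness $\Omega(\log\log n)$. To our knowledge neither bound
has been improved since, which left open whether the true ratio is doubly
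logarithmic or a power of $\log n$. We prove that it lies between two powers of
$\log n$.

\bigskip
\noindent\textbf{Tree-Structured Configurable Machine Scheduling (\tcms)}
\smallskip

\noindent An instance of \cms\ has $n\ge1$ \emph{jobs} and $k$ \emph{block types}.
Job $j$ has a \emph{demand} $d_j>0$, of which one block of type $i$ supplies
$f_j(i)\in[0,d_j]$. Each machine is set to an allowed \emph{configuration}, which
is a multiset of block types, and each of its blocks serves at most one job. A
\emph{schedule} must meet every demand, and \opt\ is the least number of machines
in a schedule.

In \tcms, the block types are the nodes of a given rooted forest. The
configurations are its \emph{antichains}, the sets of nodes in which no node is a
proper ancestor of another. The \emph{height} of the forest is the largest number
of nodes on a root-to-leaf path. A \emph{unit job} has $d_j=1$ and
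$f_j(i)\in\{0,1\}$, and the nodes with $f_j(i)=1$ are its \emph{options}.

An \emph{allocation} gives each job $j$ an integer number $x_{i,j}\ge0$ of blocks
of each type $i$, with $\sum_i f_j(i)x_{i,j}\ge d_j$. Its \emph{load} is the
maximum of $\sum_{i\in R}\sum_jx_{i,j}$ over root-to-leaf paths $R$. We work with
allocations throughout, which the following standard observation allows. (See
Appendix~\ref{app:general} for a proof.)

\begin{lemma}
\label{lem:load}
The least number of machines that can carry an allocation equals its load.
Moreover, \tcms\ with unit jobs is a special case of discrete machine minimization
in which any two intervals are nested or disjoint.
\end{lemma}

\medskip
\noindent\textbf{Our results}
\smallskip

\noindent Table~\ref{tab:bounds} collects the bounds. All our reductions are
deterministic.
\smallskip

\noindent{\bf General \tcms\ (Section~\ref{sec:hard}).}\ Our main result,
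Theorem~\ref{thm:main}, is that \tcms\ and discrete machine minimization are hard
to approximate within $\Omega(\sqrt{\log n}/\log\log n)$, unless NP has
quasi-polynomial time algorithms. The hardness persists when one machine suffices.
The reduction creates a gap of $\Omega(h)$ with an instance of size only
$2^{O(h^2\log^2h)}$.
\smallskip

\noindent{\bf \tcms\ with $O(1)$ height (Section~\ref{sec:height}).}\ On forests of
height $h$, LP rounding gives a schedule with at most $2\,\opt+h-1$ machines. For
every fixed $h$ we show that it is NP-hard to distinguish $\opt=1$ from
$\opt\ge h+1$. So the optimal ratio is exactly $h+1$. For unit jobs it is exactly
$h$.
\smallskip

\noindent{\bf \cms\ with one configuration (Section~\ref{sec:one}).}\ The hardness
proof in~\cite{CRST} for $O(1)$ configurations distinguishes one machine from two,
and that paper asks whether an asymptotic PTAS or an additive constant
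approximation exists. A short reduction from vertex cover excludes both, even for
one configuration.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|l|c|c|}
\hline
\ Problem & Approximation & Hardness\\ \hline\hline
\ Discrete machine minimization\ \ &
 \ $O\big(\frac{\log n}{\log\log n}\big)$~\cite{RT}\ \ &
 $\Omega\big(\frac{\sqrt{\log n}}{\log\log n}\big)$\\ \hline
\ \tcms & $O\big(\frac{\log k}{\log\log k}\big)$ &
 $\Omega\big(\frac{\sqrt{\log k}}{\log\log k}\big)$\\ \hline
\ \tcms, fixed height $h$ & $h+1$ & $h+1$\\ \hline
\ \tcms, fixed height $h$, unit jobs\ \ & $h$ & $h$\\ \hline
\ \cms, one configuration & $2\,\opt$ & \ $(1+\gamma)\opt+\gamma k$\ \ \\ \hline
\end{tabular}
\medskip
\caption{Bounds for $n$ jobs and $k$ block types, where $\gamma>0$ is an absolute
constant. The first two lower bounds assume that NP has no quasi-polynomial time
algorithms, and the others assume $\mathrm P\ne\mathrm{NP}$. In rows three and
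four, every smaller ratio is hard.}
\label{tab:bounds}
\end{table}

\bigskip
\noindent\textbf{Related work}
\smallskip

\noindent The closest work is that of Chuzhoy and Naor~\cite{CN}. Their
$\Omega(\log\log n)$ bound needs only the weaker assumption
$\mathrm{NP}\not\subseteq\mathrm{DTIME}(n^{O(\log\log\log n)})$. We owe them the
general plan of starting from Raz's verifier and nesting layers of jobs so that
inconsistent answers cause overlaps. What is new here is a layer that deepens most
of $O(h)$ nested sequences at once, while a correct proof is forced out of at most
one of them. Sets of pairwise inconsistent answers are cliques in the conflict
graph of Feige et al.~\cite{FGLSS}, and unavoidable cliques also drive Sandeep's
hardness result for vector scheduling~\cite{San}. Our bundling of questions along
expander walks resembles Moshkovitz's fortification~\cite{Mos}. Our upper bounds
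are direct applications of known rounding methods~\cite{BD,RT,ST}.

Chuzhoy, Guha, Khanna and Naor~\cite{CGKN} showed that the natural LP for machine
minimization has integrality gap $\Omega(\log n/\log\log n)$. For the
\emph{continuous} version, where a job may run anywhere between a release time and
a deadline, they obtained ratio $O(\sqrt{\log n/\log\log n})$; see~\cite{MS} for
later work. A recent preprint~\cite{Cube} improves this to
$O((\log n/\log\log n)^{1/3})$. Together with that result, Theorem~\ref{thm:main}
shows that the discrete version is strictly harder to approximate than the
continuous one.

With one configuration, \cms\ is a relative of max-min allocation~\cite{BD}. Nguyen
and Elbassioni~\cite{NE} recently proved that exact max-min allocation is NP-hard
with three item types. This bears on the question in~\cite{CRST} about
configurations of constant size, which we do not study.

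\bigskip
\noindent\textbf{Discussion and Open Problems}
\smallskip

\noindent Tree structure helps when the tree is shallow, since the optimal ratio
then depends on the height alone. That ratio keeps growing linearly until the
height is about $\sqrt{\log n}$. We do not determine what happens beyond this
point, and the exponent of $\log n$ remains between $1/2$ and $1$. Our construction
has $h$ stages and must name $\Omega(h)$ nodes in each, so tuning it will not give a
larger exponent. It would be interesting to know whether ratio
$(\log n)^{1/2+o(1)}$ can be achieved on trees, even in quasi-polynomial time.

Two other questions remain. One is whether polylogarithmic hardness follows from
$\mathrm P\ne\mathrm{NP}$ alone. The other is the asymptotic ratio for one
configuration, which we only place between $1+\gamma$ and $2$.

\section{Polylogarithmic hardness for \tcms}
\label{sec:hard}

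This section proves our main result by a reduction from 3-SAT to \tcms\ with unit
jobs. We use two known facts.

A \emph{label cover} instance consists of a biregular bipartite graph $(U,V,E)$,
alphabets $\Sigma$ and $\Lambda$, and a map $\pi_{uv}:\Sigma\to\Lambda$ for each
edge $uv$. Labelings $A:U\to\Sigma$ and $A':V\to\Lambda$ \emph{satisfy} $uv$ if
$\pi_{uv}(A(u))=A'(v)$. The first fact is the PCP theorem combined with parallel
repetition, in the regular form of~\cite{Fei}.

\begin{fact}[\cite{ALMSS,Fei,Raz}]
\label{fact:lc}
Given a 3-CNF formula $\varphi$ of size $N\ge2$ and $\delta\in(0,1/2]$, one can
build in time $N^{O(\log(1/\delta))}$ a label cover instance whose degrees and
alphabet sizes are $(1/\delta)^{O(1)}$, with the following property. If $\varphi$
is satisfiable, some pair of labelings satisfies every edge. Otherwise, no pair
satisfies more than a $\delta$ fraction of the edges.
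\end{fact}

The second fact is the hitting property of walks in an expander whose nontrivial
normalized eigenvalues are at most $1/2$ in absolute value.

\begin{fact}[\cite{AKS}; see~\cite{AB,Vad}]
\label{fact:walk}
There is a constant $D$ such that for any finite set $U$ one can build, in time
polynomial in $|U|$, a $D$-regular multigraph on $U$ with the following property.
If $S\subseteq U$ and $|S|\le(1-\eta)|U|$, then at most a $(1-\eta/2)^\ell$ fraction
of the $|U|D^\ell$ walks of $\ell$ steps lie entirely in $S$.
\end{fact}

\noindent{\sl Parameters.} The reduction takes $\varphi$ and integers $h\ge1$ and
$q\ge2$. Set
\[
 r=qh,\qquad \delta=1/r^2,\qquad \ell=\lceil 2q\ln r\rceil .
\]
Take the label cover instance of Fact~\ref{fact:lc}. Let $W$ be the set of walks of
$\ell$ steps in the multigraph that Fact~\ref{fact:walk} gives on $U$, and let
$U(w)$ be the set of vertices on the walk $w$. Since $(1-\frac1{2q})^\ell<1/r$,
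\begin{equation}
\label{eq:cover}
 W'\subseteq W,\quad |W'|\ge |W|/r
 \qquad\Longrightarrow\qquad
 \Big|\bigcup_{w\in W'}U(w)\Big|>\Big(1-\frac1q\Big)|U| .
\end{equation}

\noindent{\sl Overview.} We grow $r$ \emph{lanes} of nested nodes over $h$ stages.
In each stage a job picks a lane and labels some vertices of $U$. The next stage is
built beneath sets of nodes, at most one per lane, whose labels contradict each
other pairwise. An allocation that follows a satisfying labeling uses at most one
node of such a set. It loses at most one lane per stage, so it always has a free
lane in which to continue. If $\varphi$ is unsatisfiable, every allocation uses
\emph{all} nodes of some such set that meets most lanes, and the load builds up.
\smallskip

\noindent{\sl Frames, jobs and links.} A \emph{frame} $P$ has a stage in
$\{0,\dots,h\}$ and an \emph{entry} $P_\rho$ for each lane
$\rho\in[r]=\{1,\dots,r\}$. An entry is a node of the forest or the symbol $\bot$,
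and a child of $\bot$ means a new root. Frames that are created separately count as
distinct, even if their entries agree.

A frame $P$ of stage less than $h$ has a unit job $j(P,Q,w)$ for every set
$Q\subseteq[r]$ with $|Q|\ge h$ and every walk $w\in W$. The options of this job are
new nodes
\[
 b(P,Q,w,\rho,\alpha),\qquad \rho\in Q,\quad \alpha:U(w)\to\Sigma ,
\]
where $b(P,Q,w,\rho,\alpha)$ is a child of $P_\rho$. We say that this node is
\emph{in lane} $\rho$. Every node is an option of exactly one job.

A \emph{link} consists of a permutation $\tau$ of $[r]$, a vertex $v\in V$, a set
$I\subseteq[r-h+1]$, and a triple $(u_p,w_p,\alpha_p)$ for each $p\in I$, such that
\begin{enumerate}
\item[(L1)] $u_p$ is a neighbor of $v$, the walk $w_p\in W$ contains $u_p$, and
 $\alpha_p:U(w_p)\to\Sigma$;
\item[(L2)] the values $\pi_{u_pv}(\alpha_p(u_p))$, for $p\in I$, are pairwise
 distinct.
\end{enumerate}
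Write $Q_p=\{\tau(p),\tau(p+1),\dots,\tau(r)\}$, and note that $|Q_p|\ge h$ for
$p\in I$. The \emph{nodes of the link} at $P$ are
\[
 b_p=b\big(P,Q_p,w_p,\tau(p),\alpha_p\big),\qquad p\in I .
\]
They are in distinct lanes. The \emph{successor} of $P$ along the link is the frame
of the next stage obtained by replacing the entry $P_{\tau(p)}$ with its child
$b_p$, for each $p\in I$. The link \emph{misses} the other $r-|I|$ lanes, whose
entries stay the same. Algorithm~\ref{alg:reduction} gives the whole construction.

\begin{algorithm}[ht]
\KwIn{a 3-CNF formula $\varphi$ and integers $h\ge1$, $q\ge2$}
Create one frame of stage $0$, with every entry equal to $\bot$\;
\For{$t=0,\dots,h-1$}{
  \ForEach{frame $P$ of stage $t$}{
    Create all jobs $j(P,Q,w)$ and their options\;
    \lForEach{link}{create the successor of $P$ along it}
  }
}
\Return the forest and the jobs\;
\caption{Reduction from 3-SAT to \tcms}
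\label{alg:reduction}
\end{algorithm}

The parent of a node created in iteration $t$ was created in an earlier iteration,
so the forest has height at most $h$.

The sets $Q$ stop an allocation from confining itself to a few lanes. Naming an
arbitrary set for each node of a link would take about $r^2$ bits. The walks will
let us use a single chain $Q_1\supset Q_2\supset\cdots$ instead, which $\tau$ names
with $O(r\log r)$ bits. This saving gives the size bound in the first of our four
lemmas.

\begin{lemma}
\label{lem:size}
The running time of Algorithm~\ref{alg:reduction}, and hence the size of its output,
is $\exp\big(O(h\log r\log N+r^2\log^2r)\big)$.
\end{lemma}
\begin{proof}
We count links. Given $v$, there are $r^{O(1)}$ choices for $u_p$. At most
$(\ell+1)D^\ell$ walks contain $u_p$, and each has at most $|\Sigma|^{\ell+1}$
labelings. Since $\ell=O(q\log r)$ and $|\Sigma|=r^{O(1)}$, each triple has
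$\exp(O(q\log^2r))$ possibilities. The number of links is therefore at most
\[
 Z=r!\cdot|V|\cdot2^r\cdot\exp\big(O(rq\log^2r)\big)
  =\exp\big(O(\log r\log N+rq\log^2r)\big).
\]
The count did not use (L2), so the links can be listed in time $Z^{O(1)}$. There
are at most $(h+1)Z^h$ frames. Each has at most $2^r|U|D^\ell$ jobs, and each job has
at most $r|\Sigma|^{\ell+1}$ options. The bound follows from $hq=r$. \qed
\end{proof}

\begin{lemma}
\label{lem:yes}
If $\varphi$ is satisfiable, one can select an option for every job so that the
selected nodes form an antichain. In particular, $\opt=1$. Moreover, each frame of
stage $t$ then has at most $t$ lanes whose entry is \emph{covered}, meaning that it
is selected or has a selected ancestor.
\end{lemma}
\begin{proof}
Let $A,A'$ satisfy every edge. We select options stage by stage, and prove the
bound on covered entries by induction. It holds at stage $0$, as $\bot$ is never
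covered. The entries of a frame of stage $t$, and their ancestors, are options of
jobs of stages less than $t$. So whether they are covered is settled before stage
$t$ and does not change afterwards.

Let $P$ have stage $t<h$ and consider a job $j(P,Q,w)$. Since $|Q|\ge h>t$, there is
a lane $\rho\in Q$ whose entry is not covered. Select
$b(P,Q,w,\rho,A|_{U(w)})$. This node has no selected proper ancestor. As this holds
for every selected node, the selected nodes form an antichain. Each is used by one
job, so the load is $1$.

Now consider the successor of $P$ along a link. If its node $b_p$ is selected, then
$\alpha_p$ agrees with $A$, and
\[
 \pi_{u_pv}(\alpha_p(u_p))=\pi_{u_pv}(A(u_p))=A'(v).
\]
By (L2), this happens for at most one $p\in I$. An unselected $b_p$ is covered only
if the entry it replaces is covered. So the successor has at most $t+1$ lanes with a
covered entry. \qed
\end{proof}

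The next lemma is the main step. It applies to every selection, whatever its load.

\begin{lemma}
\label{lem:link}
Suppose $\varphi$ is unsatisfiable, and select one option for every job in any way.
For each frame $P$ of stage less than $h$, there is a link that misses at most
$2h-1$ lanes and whose nodes at $P$ are all selected.
\end{lemma}
\begin{proof}
Let $s=r-h+1$. We first choose $\tau$, then read off $s$ labelings of $U$, and only
then choose $v$.

For $p=1,\dots,s$, let $Q_p=[r]\setminus\{\tau(1),\dots,\tau(p-1)\}$. This set has
at least $h$ elements, so the job $j(P,Q_p,w)$ exists for every $w\in W$, and its
selected option is in a lane of $Q_p$. Let $\tau(p)\in Q_p$ be a lane that occurs
for the largest number of walks. Let $W_p$ be the set of these walks, and let
$U_p=\bigcup_{w\in W_p}U(w)$. Since $|W_p|\ge|W|/r$, implication~\eqref{eq:cover}
gives $|U_p|>(1-1/q)|U|$. Complete $\tau$ to a permutation arbitrarily. Then
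$Q_p=\{\tau(p),\dots,\tau(r)\}$, as in the definition of a link.

For each $p\in[s]$ and $u\in U_p$, fix a walk $w_{p,u}\in W_p$ that contains $u$.
The selected option of $j(P,Q_p,w_{p,u})$ has the form
\begin{equation}
\label{eq:selected}
 b\big(P,Q_p,w_{p,u},\tau(p),\alpha_{p,u}\big).
\end{equation}
Define $A_p(u)=\alpha_{p,u}(u)$, and extend $A_p$ arbitrarily to all of $U$.

Now pick $v\in V$ uniformly at random, and pick $u_1,\dots,u_s$ independently and
uniformly among its neighbors. Put $\lambda_p=\pi_{u_pv}(A_p(u_p))$. Let $X$ be the
number of indices $p$ with $u_p\notin U_p$, and let $Y$ be the number of pairs
$p<p'$ with $\lambda_p=\lambda_{p'}$. By biregularity, $u_pv$ is a uniform edge and
$u_p$ is uniform in $U$. Hence $\mathbb E[X]\le s/q\le h$.

To bound $Y$, fix $p<p'$. Define a random labeling $A'$ of $V$ by choosing, for each
$z\in V$, a uniform neighbor $u'$ and setting $A'(z)=\pi_{u'z}(A_{p'}(u'))$. The
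expected fraction of edges satisfied by $A_p$ and $A'$ is exactly
$\Pr[\lambda_p=\lambda_{p'}]$. By Fact~\ref{fact:lc}, it is at most $\delta$. Hence
$\mathbb E[Y]\le\binom s2\delta<1/2$.

Since $X+Y$ is an integer, some outcome has $X+Y\le h$. Fix such an outcome. Obtain
$I$ from $[s]$ by deleting each $p$ with $u_p\notin U_p$ and the larger index of
each pair counted by $Y$. Then $|I|\ge s-h=r-(2h-1)$. For $p\in I$, take
$w_p=w_{p,u_p}$ and $\alpha_p=\alpha_{p,u_p}$. Condition (L1) holds by construction.
Condition (L2) holds because $\pi_{u_pv}(\alpha_p(u_p))=\lambda_p$, and these values
are distinct on $I$. The nodes of this link have the form~\eqref{eq:selected}, so
they are selected. \qed
\end{proof}

\begin{lemma}
\label{lem:no}
If $\varphi$ is unsatisfiable, then $\opt>(1-2/q)h$. Moreover, for every allocation
there is a frame of stage $h$ with more than $r-2h^2$ \emph{full} lanes. Here a lane
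is full if the path from a root to its entry consists of $h$ nodes, all used by the
allocation.
\end{lemma}
\begin{proof}
Given an allocation, select for each job one option that it receives. Start at the
frame of stage $0$, and follow the link given by Lemma~\ref{lem:link} $h$ times.
Whenever a lane is not missed, its entry is replaced by a selected child. So a lane
that is missed $m$ times ends with a path of $h-m$ selected nodes.

The total number of misses is at most $h(2h-1)<2h^2$. Thus more than $r-2h^2$ lanes
are never missed, and these are full. Also, some lane is missed fewer than
$2h^2/r=2h/q$ times, so the load exceeds $h-2h/q$. \qed
\end{proof}

\begin{theorem}
\label{thm:main}
Assume that NP has no quasi-polynomial time algorithms, and let
$g(m)=\sqrt{\log m}/\log\log m$.
\begin{enumerate}
\item[(a)] For every fixed $\eps\in(0,1)$, no polynomial time algorithm
 distinguishes $\opt=1$ from $\opt>(1-\eps)h$, given an integer $h$ and an instance
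 of \tcms\ with unit jobs and height at most $h$. This holds even when
 $h=\Omega_\eps(g(n+k))$.
\item[(b)] There is a constant $\gamma>0$ such that no polynomial time algorithm
 approximates \tcms\ within $\gamma\,g(n+k)$, or discrete machine minimization
 within $\gamma\,g(n)$, on all large instances.
\end{enumerate}
\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg:reduction} with $q=\lceil2/\eps\rceil$ and
$h=\lceil\log N\rceil$. By Lemma~\ref{lem:size}, both the running time and $n+k$ are
at most $2^{Ch^2\log^2h}$, where $C\ge1$ depends only on $\eps$. This is
quasi-polynomial in $N$. By Lemmas~\ref{lem:yes} and~\ref{lem:no}, an algorithm as
in (a) would decide $\varphi$ in quasi-polynomial time.

The first frame alone has at least $2^{r-1}$ jobs, so $n$ grows with $N$. Since $g$
is increasing for large arguments, for large $N$ we have
\[
 g(n)\le g(n+k)\le\frac{\sqrt C\,h\log h}{\log(Ch^2\log^2h)}\le\sqrt C\,h .
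\]
This proves (a). For (b), take $\eps=1/2$ and $\gamma=1/(2\sqrt C)$. An algorithm
with either ratio would use at most $h/2$ machines if and only if $\varphi$ is
satisfiable. For machine minimization we use Lemma~\ref{lem:load}. \qed
\end{proof}

The bound in part (b) also holds for binary trees. Any forest can be made into a
binary tree by inserting $O(k)$ nodes that have no value to any job.

\section{\tcms\ with $O(1)$ height}
\label{sec:height}

We now show that the optimal ratio on forests of fixed height $h$ is $h+1$. The
upper bound, given by Algorithm~\ref{alg:round}, applies the bucket rounding
of~\cite{BD,ST} to the linear program that minimizes $M$ subject to
\begin{align}
 &\textstyle\sum_{i\in R}\sum_jx_{i,j}\le M
   &&\text{for all root-to-leaf paths }R, \label{lp:path}\\
 &\textstyle\sum_if_j(i)\,x_{i,j}\ge d_j
   &&\text{for all jobs }j, \label{lp:demand}\\
 &x_{i,j}\ge0 &&\text{for all }i,j. \label{lp:nonneg}
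\end{align}
Its integer solutions are the allocations of load at most $M$, so by
Lemma~\ref{lem:load} its value is at most \opt.

\begin{algorithm}[ht]
\KwIn{an instance of \tcms}
Find an optimal solution $x$ of (\ref{lp:path}--\ref{lp:nonneg}), and let
 $z_i=\sum_jx_{i,j}$\;
\ForEach{job $j$}{
  Lay out consecutive segments of length $2x_{i,j}$ on $[0,L_j)$, one for each type
   $i$, in nonincreasing order of $f_j(i)$\;
  Call $[0,1),\dots,[\lfloor L_j\rfloor-1,\lfloor L_j\rfloor)$ the \emph{buckets}
   of $j$\;
}
Assign to every bucket a type whose segment meets it, using each type $i$ at most
 $\lceil2z_i\rceil$ times\;
Give each job one block of the assigned type for each of its buckets\;
\caption{Schedule for \tcms\ of height $h$}
\label{alg:round}
\end{algorithm}

The analysis is routine, and appears in Appendix~\ref{app:height}.

\begin{lemma}
\label{lem:round}
On a forest of height $h$, Algorithm~\ref{alg:round} finds in polynomial time an
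allocation of load at most $2\,\opt+h-1$. For unit jobs, load $\opt+h-1$ can be
achieved. For any height, a randomized variant has ratio $O(\log k/\log\log k)$.
\end{lemma}

For the matching lower bound, we finish the reduction of Section~\ref{sec:hard} with
the two-job Partition gadget of~\cite{CRST}.

\begin{lemma}
\label{lem:plusone}
For every fixed $h\ge1$, it is NP-hard to distinguish $\opt=1$ from $\opt\ge h+2$ on
forests of height at most $h+1$.
\end{lemma}
\begin{proof}
Run Algorithm~\ref{alg:reduction} on $\varphi$ with $q=4h+2$, so that $r=4h^2+2h$.
By Lemma~\ref{lem:size}, this takes polynomial time. Also reduce $\varphi$ to an
instance of Partition: positive integers $a_1,\dots,a_m\le T$ with sum $2T$, which
can be split into two parts of sum $T$ if and only if $\varphi$ is satisfiable.

For each frame $P$ of stage $h$, add $2h$ isolated nodes, the \emph{spares} of $P$.
For each lane $\rho$ of $P$, add $m$ new children of $P_\rho$ and two jobs of demand
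$T$. For these two jobs, the $i$th new child has value $a_i$, each spare of $P$ has
value $T$, and all other nodes have value $0$. The height is at most $h+1$.

Suppose $\varphi$ is satisfiable, and take the antichain of Lemma~\ref{lem:yes}. In
a lane whose entry is not covered, split the new children between the two jobs
according to the partition. Each frame has at most $h$ other lanes, and we give each
of their jobs its own spare. The result has load $1$.

Suppose $\varphi$ is unsatisfiable and some allocation has load at most $h+1$. By
Lemma~\ref{lem:no}, some frame $P$ of stage $h$ has more than $r-2h^2=2h(h+1)$ full
lanes. Each spare is used at most $h+1$ times, so the spares of $P$ serve at most
$2h(h+1)$ jobs. Hence there is a full lane in which neither new job receives a
spare. Both jobs then obtain value at least $T$ from the $m$ new children. Since no
partition exists, some child is used at least twice. The path to this child has load
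at least $h+2$, a contradiction. \qed
\end{proof}

\begin{theorem}
\label{thm:height}
Fix $h\ge1$. On forests of height at most $h$, \tcms\ has a polynomial time
$(h+1)$-approximation, and an $h$-approximation for unit jobs. Neither ratio can be
improved unless $\mathrm P=\mathrm{NP}$.
\end{theorem}
\begin{proof}
The upper bounds follow from Lemma~\ref{lem:round} and $\opt\ge1$. For general jobs
and $h\ge2$, apply Lemma~\ref{lem:plusone} with $h-1$ in place of $h$. For $h=1$,
the Partition gadget on $m$ isolated nodes, without spares, gives a gap between one
and two machines~\cite{CRST}.

For unit jobs, run Algorithm~\ref{alg:reduction} with $q=2h$, which takes polynomial
time. Lemmas~\ref{lem:yes} and~\ref{lem:no} give $\opt=1$ if $\varphi$ is
satisfiable, and $\opt>h-1$, that is $\opt\ge h$, otherwise. \qed
\end{proof}

\section{\cms\ with one configuration}
\label{sec:one}

The hard instances so far have $\opt=1$ in the satisfiable case. We end by showing
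that a constant factor is also lost when \opt\ is large. We use a single
configuration with one block of each type, which amounts to a forest of height one.
(For any single configuration, treating its blocks as distinct types and applying
Lemma~\ref{lem:round} gives at most $2\,\opt$ machines.)

\begin{fact}[\cite{AK,CC}]
\label{fact:vc}
There is a constant $\beta\in(0,1/5]$ such that, given a simple cubic graph and an
integer $s$, it is NP-hard to distinguish whether the graph has a vertex cover of
size at most $s$ or has none of size at most $(1+\beta)s$.
\end{fact}

\begin{theorem}
\label{thm:one}
There is a constant $\gamma>0$ such that it is NP-hard to find a schedule with at
most $(1+\gamma)\opt+\gamma k$ machines for \cms\ with one configuration. In
particular, there is no asymptotic PTAS unless $\mathrm P=\mathrm{NP}$.
\end{theorem}
\begin{proof}
Take an instance of Fact~\ref{fact:vc}. We may assume that the graph has at most
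$3s$ edges, since otherwise it has no cover of size $s$. Create a block type for
each edge and one further type $\star$, so that $k\le4s$. For each vertex create a
job of demand $3s$. It values $\star$ at $3s$, its three incident edges at $1$, and
all other types at $0$.

Given a cover of size at most $s$, use $s$ machines. Each vertex in the cover takes
one block of type $\star$. Each other vertex takes all $s$ blocks of each incident
edge, which is possible because these vertices are pairwise nonadjacent.

Conversely, consider a schedule with $m<6s/5$ machines. If two adjacent vertices
both had no block of type $\star$, they would need $6s$ blocks from five edge types,
of which there are only $5m<6s$. So the vertices that have such a block form a cover
of size at most $m$.

Thus it is NP-hard to distinguish $\opt\le s$ from $\opt\ge(1+\beta)s$. With
$\gamma=\beta/6$, in the first case
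$(1+\gamma)\opt+\gamma k\le(1+5\gamma)s<(1+\beta)s$. This proves the first claim.
The second follows because any additive constant is at most $\gamma k$ on all large
enough graphs. \qed
\end{proof}

\appendix

\section{General \tcms}
\label{app:general}

\begin{proof}[of Lemma~\ref{lem:load}]
A machine holds at most one node of any root-to-leaf path, so the load is a lower
bound. Conversely, let $z_i=\sum_jx_{i,j}$, and let $y_i$ be the sum of $z_{i'}$
over the proper ancestors $i'$ of $i$. Place the blocks of type $i$ on machines
$y_i+1,\dots,y_i+z_i$. A node and its proper ancestors get disjoint ranges, so every
machine holds an antichain, and the largest index used is the load. If the blocks of
each type are handed to the jobs in consecutive runs, there are only $O(nk)$
different machines. The schedule can then be listed with multiplicities in
polynomial time.

For the second claim, map each node to the interval between its entry and exit times
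in a depth-first search. Two intervals are nested if one node is an ancestor of the
other, and are disjoint otherwise. So the antichains are exactly the sets of
pairwise disjoint intervals. Give each unit job the intervals of its options. \qed
\end{proof}

\section{\tcms\ with $O(1)$ height}
\label{app:height}

\begin{proof}[of Lemma~\ref{lem:round}]
We first show that the demands are met whenever each bucket is assigned a type whose
segment meets it. Fix a job $j$. Let $\phi(y)=f_j(i)$ if $y$ lies in the segment of
type $i$, and let $\phi(y)=0$ for $y\ge L_j$. Then $\phi$ is nonincreasing,
$\phi\le d_j$, and $\int_0^\infty\phi\ge2d_j$ by~\eqref{lp:demand}. A type whose
segment meets the bucket $[t-1,t)$ has value at least $\int_t^{t+1}\phi$. Summing
over $t=1,\dots,\lfloor L_j\rfloor$, the job receives at least
$\int_1^\infty\phi\ge2d_j-d_j=d_j$.

Next, assign each bucket fractionally to the types, according to the lengths of
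overlap. This uses type $i$ at most $2z_i$ times. By integrality of bipartite flows,
there is an integral assignment that uses each type $i$ at most $\lceil2z_i\rceil$
times. At most $k-1$ buckets of a job meet more than one segment. The other buckets
have only one choice, so they can be counted and subtracted from the capacities. The
remaining flow problem has polynomial size.

The load of a root-to-leaf path $R$ is at most
\[
 \sum_{i\in R}\lceil2z_i\rceil<2\sum_{i\in R}z_i+h\le2\,\opt+h .
\]
As the load is an integer, it is at most $2\,\opt+h-1$.

For unit jobs, scale down each job's variables so that they sum to $1$ over its
options, and treat the job as a single bucket. The same flow argument with
capacities $\lceil z_i\rceil$ gives load at most $\opt+h-1$.

For the randomized variant, let the buckets of Algorithm~\ref{alg:round} choose
their types independently, with the lengths of overlap as probabilities. The load of
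a path is then a sum of independent indicators with mean at most $2\,\opt$. By the
Chernoff bound, for $c>e$ it exceeds $2c\cdot\opt$ with probability at most
$(e/c)^{2c}$. This is at most $1/(2k)$ for some $c=O(\log k/\log\log k)$. There are
at most $k$ paths, so with probability at least $1/2$ the load is at most
$2c\cdot\opt$. \qed
\end{proof}

\end{document}
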